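\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\lra}{\longrightarrow}
\renewcommand{\phi}{\varphi}

\title{Exotic algebraic diffeomorphisms\\of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
  By a theorem of Lukacki\u{\i}, a diffeomorphism of the sphere~$S^n$,
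  $n\geq2$, that is isotopic to an orthogonal map is a limit of
  birational diffeomorphisms. We study the remaining, exotic, isotopy
  classes. We prove that birational diffeomorphisms are dense in the
  whole diffeomorphism group of~$S^n$ for $n=6,7,12,15$, and that
  exotic birational diffeomorphisms exist in every sufficiently large
  even dimension. The Kervaire spheres, and all elements of odd order
  in the image of Milnor's plumbing pairing, are obtained by gluing
  two discs along a birational diffeomorphism.
\end{abstract}
\begin{quote}\small
  \textit{MSC 2020:} 14P25, 14E07, 57R50, 57R60 \hfill\break
  \textit{Keywords:} Real algebraic variety, birational map, algebraic
  diffeomorphism, twisting map, exotic sphere, plumbing pairing
\end{quote}

\section{Introduction}

Let~$S^n$ be the unit sphere in~$\R^{n+1}$. A map between subsets of
Euclidean spaces is \emph{regular} if its coordinates are quotients of
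real polynomials whose denominators have no zeros on the source. An
\emph{algebraic diffeomorphism}, or \emph{birational diffeomorphism},
of~$S^n$ is a regular bijection of~$S^n$ with regular inverse. In other
words, it is a birational self-map of the quadric that is biregular at
all real points. These maps form a subgroup~$\Diff_\alg(S^n)$ of the
group~$\Diff(S^n)$, which we endow with the $C^\infty$-topology.

For~$n\geq2$ this subgroup is large. It follows from the work of
Lukacki\u{\i}~\cite{Luk} that its closure contains the identity
component of~$\Diff(S^n)$; see~\cite{KM}. Koll\'ar and Mangolte, who
proved density for all real rational surfaces, state in the
introduction of~\cite{KM} that $\Diff_\alg(S^n)$ is dense
in~$\Diff(S^n)$ for every~$n\geq2$. However, Lukacki\u{\i}'s theorem
only accounts for the two components that meet the orthogonal group,
and for most~$n\geq6$ there are others. We call their elements
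\emph{exotic}.

Indeed, let~$\Theta_{n+1}$ be the group of oriented homotopy
$(n+1)$-spheres, and let~$n\geq5$. This is a finite abelian
group~\cite{KerM}. By theorems of Smale and Cerf~\cite{Cerf}, gluing
two discs along an orientation preserving diffeomorphism defines an
isomorphism
\[
\pi_0\Diff^+(S^n)\lra\Theta_{n+1}.
\]

\begin{dfn}
  We denote by~$\Theta^\alg_{n+1}$ the subgroup of~$\Theta_{n+1}$
  formed by the classes of the orientation preserving algebraic
  diffeomorphisms of~$S^n$.
\end{dfn}

By Lukacki\u{\i}'s theorem, $\Diff_\alg(S^n)$ is dense in~$\Diff(S^n)$
if and only if $\Theta^\alg_{n+1}=\Theta_{n+1}$. The density statement
thus raises the following question: which exotic spheres can be glued
algebraically?

The closest earlier results that we know of are the explicit exotic
diffeomorphisms found by Dur\'an for~$S^6$~\cite{Duran}, and by
Speran\c{c}a for $S^7$ and~$S^9$~\cite{Sper}. They have the form
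$z\mapsto g(z)\cdot z$, where $g$ is an equivariant map into the unit
quaternions. To our knowledge, density has not been established in any
dimension where $\Theta_{n+1}\neq0$. We prove it in four such
dimensions, including the first two.

\begin{thm}\label{thdense}
  The group~$\Diff_\alg(S^n)$ is dense in~$\Diff(S^n)$ for $n=6$, $7$,
  $12$ and~$15$.
\end{thm}

Our main result is that exotic algebraic diffeomorphisms are not an
accident of low dimensions.

\begin{thm}\label{thmain}
  Let~$n\geq6$ be an even integer.
\begin{enumerate}
\item If~$n\equiv0\pmod4$, then the Kervaire sphere belongs
  to~$\Theta^\alg_{n+1}$. Hence $\Theta^\alg_{n+1}\neq0$
  if~$n\neq12,28,60,124$.
\item If~$n\equiv2\pmod4$, then $\Theta^\alg_{n+1}$ contains an element
  of order at least $2^{n/2-o(n)}$, as $n$ tends to infinity.
\end{enumerate}
In particular, every sphere of sufficiently large even dimension has an
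exotic algebraic diffeomorphism.
\end{thm}

Both theorems rest on an algebraic realization of Milnor's plumbing
pairing
\[
\sigma_{p,q}\colon\pi_p(\SO(q))\otimes\pi_q(\SO(p))\lra\Theta_{p+q+1},
\]
whose definition is recalled in Section~\ref{setwist}.

\begin{thm}\label{thplumb}
  Let $p$ and $q$ be positive integers with~$p+q\geq5$. Then
  $8\,\sigma_{p,q}(\alpha,\beta)$ belongs to~$\Theta^\alg_{p+q+1}$ for
  all $\alpha$ and~$\beta$. In particular, $\Theta^\alg_{p+q+1}$
  contains all elements of odd order in the image of~$\sigma_{p,q}$.
\end{thm}

We do not decide whether $\Theta^\alg_{n+1}=\Theta_{n+1}$ for
all~$n\geq5$. The first case that remains open is~$n=8$. We have
nothing to say about~$S^4$.

The idea of the proof is as follows. A \emph{twisting map} moves one
group of coordinates by a transformation that depends regularly on the
others. Such maps were used to prove transitivity theorems by Biswas
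and Huisman on the torus~\cite{BH}, and by Huisman and Mangolte
on~$S^2$~\cite{HM}. A twisting map~$b$ of~$S^n$ by rotations is always
isotopic to the identity. We conjugate it by a second twisting map~$a$
that does have real singular points. If the poles of~$a$ lie on a
$b$-invariant divisor, and if $b$ agrees with the identity to
sufficiently high order along that divisor, then the poles cancel
in~$aba^{-1}$. The isotopy, on the other hand, does not survive the
conjugation. The main difficulty is to construct~$a$ with invariant
poles in a prescribed homotopy class.

The paper is organized as follows. In Section~\ref{sereg} we represent
homotopy classes of orthogonal groups by regular maps. In
Section~\ref{setwist} we construct the algebraic
diffeomorphisms~$aba^{-1}$ and determine their isotopy classes. The
maps~$a$ are produced in Section~\ref{seadm}, which also contains the
proof of Theorem~\ref{thplumb}. Theorems~\ref{thmain}
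and~\ref{thdense} are proved in Sections~\ref{semain}
and~\ref{sedense}.

\section{Regular maps into orthogonal groups}
\label{sereg}

For even~$m$, let $\cJ(m)\cong\Or(m)/\Un(m/2)$ be the set of
skew-symmetric matrices in~$\Or(m)$, that is, of orthogonal complex
structures on~$\R^m$. The group~$\SO(m)$ acts transitively on each
component of~$\Or(m)$ by left multiplication, and on each component
of~$\cJ(m)$ by conjugation.

The following lemma is a special case of a theorem of Bochnak and
Kucharz~\cite{BK}.

\begin{lem}\label{leBK}
  Let~$Y$ be $\Or(m)$ or~$\cJ(m)$. A continuous map $\phi\colon S^k\to
  Y$ that is homotopic to a regular map~$\phi_0$ is a uniform limit of
  regular maps.
\end{lem}

\begin{proof}
  Cutting the homotopy into small steps, we write $\phi=g_1\cdots
  g_r\cdot\phi_0$, where the $g_\nu\colon S^k\to\SO(m)$ are continuous
  and close to~$1$. Then $g_\nu=(1+M_\nu)(1-M_\nu)^{-1}$ with~$M_\nu$
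  continuous and skew-symmetric. It suffices to approximate
  each~$M_\nu$ by a skew-symmetric polynomial matrix.
\end{proof}

\begin{prop}\label{prreg}
  Let~$Y$ be $\Or(m)$ or~$\cJ(m)$, and let~$k\geq1$. Every continuous
  map $\phi\colon S^k\to Y$ is homotopic to a regular map.
\end{prop}

\begin{proof}
  By Atiyah, Bott and Shapiro~\cite{ABS}, every element of the stable
  group~$\pi_k(\Or)$ is represented by a linear map $(u_0,u)\mapsto
  u_0+J(u)$ that comes from a Clifford module. Bott's isomorphism
  $\pi_{k}(\Or/\Un)\to\pi_{k+1}(\Or)$ sends the class of a map~$J$ to
  the class of
  \begin{equation}\label{eqbott}
  (u,\theta)\longmapsto\exp(\theta J(u))=\cos\theta+\sin\theta\,J(u),
  \qquad 0\leq\theta\leq\pi,
  \end{equation}
  see~\cite[\S24]{MT}. Hence the elements of~$\pi_k(\Or/\Un)$ are
  represented by linear maps as well. It follows that there is a
  constant matrix~$w$, in~$\Or(N)$ or in~$\cJ(N)$ respectively, such
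  that $\phi\oplus w$ is homotopic to a regular map. By
  Lemma~\ref{leBK}, there is a regular map~$\psi$ into $\Or(m+N)$
  or~$\cJ(m+N)$ that is as close to~$\phi\oplus w$ as we wish.

  We return to size~$m$ by the classical formula for the characteristic
  function of a unitary colligation. Write $g\in\Or(m+N)$ as a block
  matrix~$(g_{\mu\nu})$. If $w+g_{22}$ is invertible, put
  \[
  \kappa(g)=g_{11}-g_{12}(w+g_{22})^{-1}g_{21}.
  \]
  For~$v\in\R^m$ and $z=-(w+g_{22})^{-1}g_{21}v$, one has
  $g(v,z)=(\kappa(g)v,-wz)$. Comparing norms, we see that $\kappa(g)$
  is orthogonal. If $g$ and $w$ are skew-symmetric, so is~$\kappa(g)$.
  Finally, $\kappa(\phi\oplus w)=\phi$. Therefore $\kappa\circ\psi$ is
  a regular map into~$Y$ that is close to~$\phi$, hence homotopic to
  it.
\end{proof}

\section{Conjugates of twisting maps}
\label{setwist}

We recall Milnor's pairing; see \cite{Milnor,Lawson,ABK}. Let
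$n=p+q\geq5$. Represent $\alpha\in\pi_p(\SO(q))$ and
$\beta\in\pi_q(\SO(p))$ by smooth maps on $\R^p$ and~$\R^q$ that are
equal to~$1$ outside balls centered at the origin. The commutator of
\begin{equation}\label{eqmilnor}
(x,y)\longmapsto(x,\alpha(x)y)
\qquad\text{and}\qquad
(x,y)\longmapsto(\beta(y)x,y)
\end{equation}
is supported in the product of these balls. It therefore defines a
diffeomorphism of~$S^n$, whose class is~$\sigma_{p,q}(\alpha,\beta)$.
The pairing is bilinear, and
$\sigma_{q,p}(\beta,\alpha)=\pm\sigma_{p,q}(\alpha,\beta)$. Up to sign,
$\sigma_{p,q}(\alpha,\beta)$ is the boundary of the plumbing of the
$D^{q+1}$-bundle over~$S^{p+1}$ defined by~$\alpha$ with the
$D^{p+1}$-bundle over~$S^{q+1}$ defined by~$\beta$. Signs will play no
role.

We write the points of~$S^n$ as $(x,y,t)\in\R^p\times\R^q\times\R$, and
we put
\[
D=\{(x,t)\in\R^p\times\R\;:\;|x|^2+t^2\leq1\}.
\]

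\begin{dfn}
  An \emph{admissible pair} $(\hat A,h)$ consists of a polynomial
  $h\geq0$ in $|x|^2$ and~$t$ that has no zeros on~$\partial D$, and a
  regular map~$\hat A$ from~$D$ to the real $q\times q$ matrices, such
  that $A=\hat A/h$ takes values in~$\SO(q)$ wherever~$h\neq0$. The
  class of~$A|_{\partial D}$ in~$\pi_p(\SO(q))$ is then called
  \emph{admissible}.
\end{dfn}

Taking products and transposes, one sees that the admissible classes
form a subgroup. The image in~$\pi_p(\SO(q+1))$ of an admissible class
is admissible.

\begin{prop}\label{prtwist}
  If~$\alpha\in\pi_p(\SO(q))$ is admissible, then
  $\sigma_{p,q}(\alpha,\beta)\in\Theta^\alg_{n+1}$ for
  every~$\beta\in\pi_q(\SO(p))$.
\end{prop}

\begin{proof}
  Let~$(\hat A,h)$ be an admissible pair for~$\alpha$, and let
  $e=(0,1)\in S^q\subset\R^q\times\R$. By Proposition~\ref{prreg}, we
  may represent~$\beta$ by a regular map $\beta\colon S^q\to\SO(p)$.
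  Multiplying by a constant, we may assume that~$\beta(e)=1$.

  The function~$|y|^2+h^6$ has no zeros on~$S^n$, because $y=0$ implies
  $(x,t)\in\partial D$. Since $\hat A\hat A^T=h^2$, the formula
  \[
  c(x,y,t)=
  \frac{\bigl(2h^2\hat A(x,t)^Ty,\;|y|^2-h^6\bigr)}{|y|^2+h^6}
  \]
  defines a regular map $c\colon S^n\to S^q$. Where~$h\neq0$, it is the
  inverse stereographic image of~$A^{-1}y/h^3$. On the dense open
  subset~$\{h\neq0\}$ of~$S^n$ we define
  \begin{equation}\label{eqf}
  f(x,y,t)=(x',y',t),\qquad
  x'=\beta(c)\,x,\qquad y'=A(x',t)A(x,t)^{-1}y.
  \end{equation}
  This makes sense because $|x'|=|x|$, so that $h(x',t)=h(x,t)$.

  We show that $f$ extends to a regular map on~$S^n$. If $F$ is a
  regular function, and $z$ and $z'$ are regular maps from~$S^n$ to its
  domain, then $F(z')-F(z)$ lies in the ideal generated by the
  coordinates of~$z'-z$ in the ring of regular functions on~$S^n$. Now
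  $c\equiv e\pmod{h^2}$. Hence $x'\equiv x\pmod{h^2}$, and
  \[
  \hat A(x',t)=\hat A(x,t)+h^2E
  \]
  for a regular matrix~$E$ on~$S^n$. Consequently
  \[
  y'=h^{-2}\hat A(x',t)\hat A(x,t)^Ty=y+E\,\hat A(x,t)^Ty
  \]
  is regular, as required. Moreover, $A(x',t)^{-1}y'=A(x,t)^{-1}y$, so
  that $c\circ f=c$. It follows that the map obtained from the
  pointwise inverse of~$\beta$ is the inverse of~$f$. Thus
  $f\in\Diff_\alg(S^n)$.

  It remains to find the isotopy class of~$f$. By Hadamard's lemma, the
  above argument also works in the ring of smooth functions, and with
  parameters. A smooth homotopy of~$\beta$ that preserves the
  condition~$\beta(e)=1$ therefore induces an isotopy of~$f$. So we may
  assume that $\beta$, seen as a map on~$\R^q=S^q\setminus\{e\}$, is
  equal to~$1$ outside an arbitrarily small ball centered at~$0$.

  Choose~$0<\delta\leq1/2$ such that $h>0$ on
  $U=\{(x,y,t)\in S^n:|y|\leq\delta\}$. If the ball is small enough,
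  then $f$ is supported in the interior of~$U$, and on~$U$ one has
  $f=aba^{-1}$, where
  \[
  a(x,y,t)=(x,A(x,t)y,t),\qquad b(x,y,t)=(\beta(y/h^3)x,y,t).
  \]
  In the definition of~$b$ we may deform~$h$ linearly to~$1$. Next, we
  may deform~$A$ on the shell $1-\delta^2\leq|x|^2+t^2\leq1$ until
  $A(x,t)=1$ for~$t\leq0$ and $A(x,t)=\alpha(x)$ for~$t>0$, where
  $\alpha$ is supported in~$|x|\leq1/2$. Both deformations change~$f$
  by an isotopy.

  Now $fb^{-1}$ is supported in the set where $|x|\leq1/2$,
  $|y|\leq\delta$ and~$t>0$. In the coordinates~$(x,y)$ on this set, it
  is the commutator of the maps~\eqref{eqmilnor}. Finally, the maps
  $(x,y,t)\mapsto(\beta(\lambda y)x,y,t)$, for $0\leq\lambda\leq1$,
  connect~$b$ to a rotation. Hence the class of~$f$
  is~$\pm\sigma_{p,q}(\alpha,\beta)$.
\end{proof}

\section{Admissible classes}
\label{seadm}

We begin with some pairs for which $h$ vanishes at the origin only.
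Let~$\tau_{k}\in\pi_{k-1}(\SO(k))$ be the class of the tangent bundle
of~$S^k$. For $k=3,7$, let $\rho_k\in\pi_k(\SO(k))$ be the class of
conjugation by the unit quaternions or octonions. We write~$\eta$ for
the suspensions of the Hopf map.

\begin{lem}\label{leex}
  The following classes are admissible:
\begin{enumerate}
\item $\tau_{p+1}\in\pi_p(\SO(p+1))$;
\item $\rho_3\in\pi_3(\SO(3))$, $\rho_3\circ\eta\in\pi_4(\SO(3))$ and
  $\rho_7\circ\eta\in\pi_8(\SO(7))$;
\item a class in~$\pi_{2r}(\SO(2r))$ whose image
  in~$\pi_{2r}(\SO(2r+1))$ is~$\tau_{2r+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
  For statement~1, let~$A$ be the reflection along~$(x,t)$ composed
  with a fixed reflection~\cite[\S23]{Steenrod}, and
  let~$h=|x|^2+t^2$.

  For statement~2, let~$u(x,t)$ be a polynomial map into the
  quaternions or the octonions, let $\hat A$ act on the imaginary
  elements by~$v\mapsto uv\bar u$, and let~$h=|u|^2$. The
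  choice~$u=t+x$ gives~$\rho_3$. For $r=1,3$, write
  $x=(z,v)\in\C\times\C^r$ and take
  \[
  u=(t,\;|z|^2-|v|^2,\;2zv),\qquad\text{so that}\qquad h=t^2+|x|^4.
  \]
  On~$\partial D$, the map~$u/|u|$ is the suspension of the Hopf
  construction on the loop~$z\mapsto z\cdot1$ in~$\Un(r)$. Its class
  is~$r\eta=\eta$. This gives the two other classes.

  For statement~3, identify $\R^{2r}$ with~$\C^r$ and put
  \[
  A(x,t)=1-\frac{2i\,xx^*}{t+i|x|^2}\in\Un(r),\qquad h=t^2+|x|^4.
  \]
  On~$\partial D$, this matrix is the identity on~$x^\perp$, and it
  multiplies~$x$ by a number that runs once around the unit circle as
  $t$ goes from $-1$ to~$1$. Up to homotopy and sign, this is the
  characteristic map of the bundle
  $\Un(r+1)\to S^{2r+1}$~\cite[\S24]{Steenrod}, which is a reduction of
  the tangent frame bundle.
\end{proof}

These examples are polynomial on the spheres~$|x|=\mathrm{const}$, and
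polynomial maps from spheres to orthogonal groups are
scarce~\cite{Wood}. In order to obtain stably nontrivial classes in all
the dimensions we need, we let~$A$ be singular along a sphere of
codimension~$2$ instead.

\begin{prop}\label{prvortex}
  Let~$p\equiv3\pmod4$. There is an admissible class
  in~$\pi_p(\SO(p))$ whose image in~$\pi_p(\SO)\cong\Z$ is $4$ times a
  generator.
\end{prop}

\begin{proof}
  Write~$p=2k+1$. The fibrations $\cJ(m)\to\cJ(m+2)\to S^m$ show that a
  generator of~$\pi_{p-1}(\Or/\Un)$ comes from~$\cJ(p+1)$. By
  Proposition~\ref{prreg}, it is represented by a regular map
  $J_+\colon S^{p-1}\to\cJ(p+1)$. Let~$J$ be the upper left $p\times p$
  block of~$J_+$. It kills the unit vector~$v=J_+e_{p+1}\in\R^p$, and
  it is a complex structure on~$v^\perp$. Thus $J$ has the eigenvalues
  $i$ and~$-i$, each with multiplicity~$k$. We extend~$J$ to a
  skew-symmetric rational matrix on~$\R^p$ without poles on~$S^{p-1}$.

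  Put
  \[
  s=|x|^2-\tfrac14,\qquad w=\tfrac12+it,\qquad
  \zeta=|x|^2-w^2=s+t^2-it,\qquad g=\zeta\bar\zeta.
  \]
  The real zero set of~$g$ is the sphere $K=\{s=t=0\}$, and near~$K$
  the function~$g$ is comparable to the square of the distance to~$K$.
  Let~$\cO$ be the ring of complex rational functions of~$(x,t)$
  without poles on~$K$. It is factorial, and $\zeta$, $\bar\zeta$
  and~$s$ are pairwise nonassociate primes of~$\cO$. We will take
  for~$A$ the Cayley transform $(s+S)(s-S)^{-1}$ of a skew-symmetric
  matrix~$S$ that is prescribed modulo~$\zeta$.

  \emph{The interpolation condition.} On~$K$ one has $x/w=2x\in
  S^{p-1}$. Hence $\hat J=J(x/w)$ has entries in~$\cO$. The minors of
  size~$k+2$ of~$1+iJ(u)$ vanish on~$S^{p-1}$, so they are divisible
  by~$|u|^2-1$. Substituting~$u=x/w$, we find that $1+i\hat J$ has rank
  at most~$k+1$ modulo~$\zeta$.

  Write $(1+it)\hat J=T_1+iT_2$, where $T_1$ and $T_2$ are real
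  rational skew-symmetric matrices, and put
  \[
  S_0=tT_1+(s+t^2)T_2.
  \]
  Modulo~$\zeta$ one has $s+t^2\equiv it$ and $t(1+it)\equiv-is$.
  Therefore
  \begin{equation}\label{eqcong}
  s-S_0\equiv s\,(1+i\hat J)\pmod\zeta.
  \end{equation}
  On~$K$ one has $T_1=J(2x)$ and~$T_2=0$. Hence $S_0=S_*+O(g)$
  near~$K$, where
  \[
  S_*(x,t)=2t\,|x|\,J(x/|x|)
  \]
  is a continuous skew-symmetric matrix on~$D$.

  \emph{The matrix~$S$.} Write $S_0=N/d$ with real polynomial entries,
  where $d$ has no zeros on~$K$. The matrix $S_1=dN/(d^2+g)$ is regular
  on~$D$, and congruent to~$S_0$ modulo~$g\cO$. Thus $(S_*-S_1)/g$ is
  bounded and continuous on~$D\setminus K$. Cut it off in a small
  neighborhood of~$K$, approximate the result uniformly on~$D$ by a
  skew-symmetric polynomial matrix~$R$, and put~$S=S_1+gR$. Given
  any~$\varepsilon>0$, we obtain in this way a regular skew-symmetric
  matrix~$S$ on~$D$ such that
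  \[
  S\equiv S_0\pmod{g\cO}
  \qquad\text{and}\qquad
  \|S-S_*\|\leq\varepsilon\sqrt g\quad\text{on }D.
  \]

  For a real skew-symmetric $p\times p$ matrix~$S'$ with eigenvalues
  $0,\pm i\lambda_1,\ldots,\pm i\lambda_k$, the expression
  \[
  \Delta(S')=\frac{\det(s-S')}{s}=\prod_{\nu=1}^k(s^2+\lambda_\nu^2)
  \]
  is a polynomial in~$s$ and the entries of~$S'$. The formula
  \begin{equation}\label{eqcayley}
  C(S')=(s+S')(s-S')^{-1}=\frac{2\operatorname{adj}(s-S')}{\Delta(S')}-1
  \end{equation}
  shows that the Cayley transform extends continuously, with values
  in~$\SO(p)$, to the locus~$\Delta\neq0$. For~$S_*$ all
  the~$\lambda_\nu$ are equal to~$2|t||x|$, and $s^2+4t^2|x|^2$ is
  bounded below on~$D$ by a positive multiple of~$g$. The eigenvalues
  of a skew-symmetric matrix are $1$-Lipschitz in the operator norm.
  Hence, for small~$\varepsilon$, there is~$c>0$ such that
  \begin{equation}\label{eqlower}
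  \Delta(S')\geq c\,g^k\quad\text{on }D
  \end{equation}
  for all~$S'$ on the segment from $S$ to~$S_*$. In particular,
  $A=C(S)$ is defined on~$D\setminus K$, and is homotopic there
  to~$C(S_*)$.

  \emph{The poles of~$A$.} By~\eqref{eqcong}, the matrix~$s-S$ has
  corank at least~$k$ modulo~$\zeta$. Hence $\zeta^k$ divides its
  determinant, and therefore divides~$\Delta(S)$, in~$\cO$.
  Since~$\Delta(S)$ is real, it is divisible by~$g^k$. So the rational
  function~$\Delta(S)/g^k$ has no poles on~$D$. By~\eqref{eqlower} it
  has no zeros on~$D$ either. It follows from~\eqref{eqcayley} that
  $g^kA$ is regular on~$D$. Thus $(g^kA,g^k)$ is an admissible pair.

  \emph{The class of~$A$.} One has $C(S_*)=\exp(\theta J(u))$, where
  $u=x/|x|$ and $\theta=2\arg(s+2it|x|)$. When $t$ goes from $-1$
  to~$1$ on~$\partial D$, the number~$s+2it|x|$ turns once around the
  origin, starting at~$-1/4$. Hence the class of~$A$ is that of the map
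  \[
  (u,\theta)\longmapsto\exp(\theta J(u)),\qquad-2\pi\leq\theta\leq2\pi,
  \]
  defined on the suspension of~$S^{p-1}$. In~$\SO(p+1)$, this map
  differs from $\exp(\theta J_+(u))$ by the rotation of angle~$\theta$
  in the plane spanned by $e_{p+1}$ and~$v(u)$. That factor is stably
  null-homotopic. Indeed, after adding one dimension we can deform~$v$
  to a constant, and the factor then depends on~$\theta$ only. Finally,
  cut the interval~$[-2\pi,2\pi]$ into four pieces of length~$\pi$. On
  each of them, $\exp(\theta J_+(u))$ is Bott's
  generator~\eqref{eqbott} multiplied by the constant
  $\pm1\in\SO(p+1)$. This proves the proposition.
\end{proof}

\begin{cor}\label{coadm}
  If~$3\leq p\leq q$, then $8\alpha$ is admissible for
  every~$\alpha\in\pi_p(\SO(q))$.
\end{cor}

\begin{proof}
  The group~$\pi_p(\SO)$ has order at most~$2$
  unless~$p\equiv3\pmod4$. By Proposition~\ref{prvortex}, $4\alpha$ is
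  in all cases the sum of an admissible class and an element of the
  kernel~$\Lambda$ of $\pi_p(\SO(q))\to\pi_p(\SO)$. If~$q\geq p+2$,
  then~$\Lambda=0$. If~$q=p+1$, then $\Lambda$ is generated
  by~$\tau_{p+1}$, which is admissible by Lemma~\ref{leex}.

  Let~$q=p$. The kernel of $\pi_p(\SO(p))\to\pi_p(\SO(p+1))$ is a
  quotient of $\pi_{p+1}(S^p)=\Z/2$, and its image consists of classes
  with Euler number~$0$. If~$p$ is odd, $\tau_{p+1}$ has Euler
  number~$2$, so $\Lambda$ has order at most~$2$ and we are done.
  If~$p$ is even, both $\tau_{p+1}$ and $\pi_p(\SO)$ have order at
  most~$2$, so that~$8\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thplumb}]
  By symmetry we may assume that~$p\leq q$. If~$p\leq2$, then
  $\pi_q(\SO(p))=0$. If~$p\geq3$, then
  $8\sigma_{p,q}(\alpha,\beta)=\sigma_{p,q}(8\alpha,\beta)$ belongs
  to~$\Theta^\alg_{p+q+1}$ by Corollary~\ref{coadm} and
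  Proposition~\ref{prtwist}.
\end{proof}

\section{Proof of Theorem~\ref{thmain}}
\label{semain}

Let~$n=4r$, and let~$\alpha$ be the class of Lemma~\ref{leex}.3. Then
$\sigma_{2r,2r}(\alpha,\alpha)$ is the boundary of the plumbing of two
copies of the tangent disc bundle of~$S^{2r+1}$, which is the Kervaire
sphere. It belongs to~$\Theta^\alg_{n+1}$ by
Proposition~\ref{prtwist}. By the theorems of Browder~\cite{Browder}
and of Hill, Hopkins and Ravenel~\cite{HHR}, the Kervaire sphere is
exotic unless $n+2$ is one of $2,6,14,30,62,126$. This proves
statement~1.

Now let~$n=4m-2$, with~$m$ large. Write $m=j+l$ with $j\leq l\leq j+1$,
and put $p=4j-1$ and~$q=4l-1$. By Barratt and Mahowald~\cite{BM}, the
map $\pi_k(\SO(N))\to\pi_k(\SO)$ is onto for $N\geq13$ and~$k<2N-1$. We
may therefore choose $\alpha\in\pi_p(\SO(q))$ and
$\beta\in\pi_q(\SO(p))$ that stabilize to generators. Let~$r$ be the
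order of~$\sigma_{p,q}(\alpha,\beta)$. By Theorem~\ref{thplumb}, it
suffices to show that $r\geq2^{2m-o(m)}$. We do so by Milnor's
method~\cite{Milnor}, combined with an index theorem.

The boundary connected sum of $r$ copies of the plumbing can be closed
up by a disc. The result is a closed spin manifold~$M$ of
dimension~$4m$, with cohomology in degrees $0$, $4j$, $4l$ and~$4m$
only. Its signature is zero: if~$j=l$, both bundles have Euler
number~$0$, so the intersection form is hyperbolic.

Let~$x_k\in H^{4k}(M;\Q)$ be the components of the Chern character
of~$TM\otimes\C$. In terms of the Bernoulli numbers, put
\[
\mu_k=-\frac{B_{2k}}{4k},\qquad a_k=4^k(4^k-2).
\]
The total $\hat A$-class of~$M$ is $\exp(\sum_{k\geq1}\mu_kx_k)$, and
its total $L$-class is $\exp(-\sum_{k\geq1}a_k\mu_kx_k)$. Let
$X=\int_Mx_m$. Let $Y=\int_Mx_jx_l$ if~$j\neq l$, and
$Y=\frac12\int_Mx_j^2$ if~$j=l$. The Chern character of the
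complexification of a stable generator over~$S^{4k}$ has integral
$\pm1$ or~$\pm2$. Hence $|Y|$ is one of $r$, $2r$ and~$4r$.

The signature theorem, and the integrality of the index of the Dirac
operator twisted by the virtual bundle~$TM\otimes\C-\C^{4m}$, give
\[
a_m\mu_mX=a_ja_l\mu_j\mu_lY
\qquad\text{and}\qquad
X+(\mu_j+\mu_l)Y\in\Z.
\]
Let~$d_k$ be the denominator of~$\mu_k$. Then $d_jd_lX$ is a nonzero
integer. Since $a_m\geq a_ja_l$, we obtain
\[
4r\;\geq\;|Y|\;\geq\;\frac{|\mu_m|}{d_jd_l\,|\mu_j\mu_l|}.
\]
One has $|\mu_k|\sim(2k-1)!/(2\pi)^{2k}$, so that
$|\mu_m/\mu_j\mu_l|=2^{2m+o(m)}$. By the von Staudt--Clausen theorem,
$d_k\leq4k(2k+1)^{\nu}$, where $\nu$ is the number of divisors of~$2k$.
Hence~$d_k=2^{o(k)}$. This proves statement~2.\qed

\begin{ex}
  The diffeomorphism of statement~1 can be written down. On the
  sphere $S^{4r}\subset\C^r\times\C^r\times\R$ it is given
  by~\eqref{eqf}, with
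  \[
  h=t^2+|x|^4,\qquad
  A(x,t)=1-\frac{2i\,xx^*}{t+i|x|^2},\qquad
  \beta(z,\tau)=1-\frac{2\,zz^*}{(1+i\tau)^2}.
  \]
  Here $\beta\colon S^{2r}\to\Un(r)$ is Steenrod's characteristic
  map~\cite[\S24]{Steenrod}, which is regular. For~$r=2$ this is an
  exotic algebraic diffeomorphism of~$S^8$.
\end{ex}

\section{Proof of Theorem~\ref{thdense}}
\label{sedense}

We have to show that $\Theta^\alg_{n+1}=\Theta_{n+1}$ for the groups
\[
\Theta_7=\Z/28,\qquad\Theta_8=\Z/2,\qquad
\Theta_{13}=\Z/3,\qquad\Theta_{16}=\Z/2,
\]
see~\cite{KerM}. We use the following computations of
Frank~\cite{Frank}; see also \cite[Satz~12.1]{Stolz} and~\cite{Sper}.
\begin{itemize}
\item For $k=4,8$, the plumbing of the pullback~$\eta^*TS^k$
  over~$S^{k+1}$ with the bundle over~$S^k$ that
  generates~$\pi_{k-1}(\SO(k+1))$ has as its boundary the exotic sphere
  of dimension~$2k$.
\item The image of~$\sigma_{3,6}$ contains the elements of order~$3$
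  of~$\Theta_{10}=\Z/6$.
\end{itemize}

Let~$n=6$. The plumbing that bounds $\sigma_{3,3}(\rho_3,\rho_3)$ has a
hyperbolic intersection form, and $p_1$ takes the value~$\pm4$ on each
of the two zero sections. The Eells--Kuiper invariant~\cite{EK} of its
boundary is therefore $\pm32/(2^7\cdot7)=\pm1/28$. Hence
$\sigma_{3,3}(\rho_3,\rho_3)$ generates~$\Theta_7$. It belongs
to~$\Theta_7^\alg$ by Lemma~\ref{leex} and Proposition~\ref{prtwist}.

Let $n=2k-1$, where $k=4$ or~$8$. Denote by $L,R\in\pi_{k-1}(\SO(k))$
the classes of left and right multiplication by the unit quaternions or
octonions. Then $L$ stabilizes to a generator,
$\tau_k=\pm(L+R)$, and the image of~$\rho_{k-1}$ is~$L-R$. Since
$\eta$ is a suspension of order~$2$, the image
of~$\rho_{k-1}\circ\eta$ in~$\pi_k(\SO(k))$ is~$\tau_k\circ\eta$. Thus
$\sigma_{k,k-1}(\rho_{k-1}\circ\eta,L)$ generates~$\Theta_{2k}$, and we
conclude as before.

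Finally, let~$n=12$. By Theorem~\ref{thplumb}, it suffices to show
that~$\sigma_{3,9}\neq0$. This follows from a composition argument of
the kind used in~\cite{ABK}. The image of~$\rho_3$
in~$\pi_3(\SO(6))=\Z$ is twice a generator. Hence there is
$\beta\in\pi_6(\SO(3))$ such that $\sigma_{3,6}(\rho_3,\beta)$ has
order~$3$. Write $y=(y',y'')\in\R^3\times\R^3$, where $\rho_3$ acts
on~$y'$. The commutator of the maps~\eqref{eqmilnor} preserves~$y''$.
It therefore defines an element $\xi\in\pi_3\Diff_c(\R^6)$, where
$\Diff_c$ denotes the group of compactly supported diffeomorphisms.

Let $\gamma\colon S^6\to S^3$ be a based map of order~$3$, and define
$\beta'\in\pi_9(\SO(3))$ by $\beta'(y',z)=\beta(y',\gamma(z))$. The
commutator that defines $\sigma_{3,9}(\rho_3,\beta')$ corresponds in
the same way to~$\xi\circ\gamma$. The natural homomorphisms
\[
\pi_k\Diff_c(\R^6)\lra\Theta_{k+7}=\pi_{k+7}(\mathrm{PL}/\Or)
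\lra\pi_{k+7}(\mathrm{G}/\Or)
\]
are induced by maps of spaces~\cite{CS}, so they commute with
composition. In Toda's notation~\cite{Toda}, the image of~$\xi$
in~$\pi_{10}(\mathrm{G}/\Or)$ is~$\pm\beta_1$, and $\gamma$ stabilizes
to~$\pm\alpha_1$. The image of~$\xi\circ\gamma$ is
thus~$\pm\alpha_1\beta_1$, which generates
$\pi_{13}(\mathrm{G}/\Or)=\Z/3$. It follows that
$\sigma_{3,9}(\rho_3,\beta')\neq0$.\qed

\end{document}
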